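\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\A{\mathbb A}\def\C{\mathbb C}\def\F{\mathbb F}\def\Q{\mathbb Q}
\def\Z{\mathbb Z}\def\T{\mathbb T}\def\O{\mathcal O}
\def\CA{\mathcal A}\def\CC{\mathcal C}\def\CE{\mathcal E}\def\CF{\mathcal F}
\def\CG{\mathcal G}\def\CH{\mathcal H}\def\CI{\mathcal I}\def\CY{\mathcal Y}
\def\CZ{\mathcal Z}\def\GL{\mathrm{GL}}\def\Xbar{\overline X}
\def\Qbar{\overline{\Q}}\def\LLcheck{\widetilde\pi}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\rec}{rec}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\swapnumbers
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
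\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\title[Local Langlands in families in characteristic $p$]
{The local Langlands correspondence for $\GL_n$ in $p$-adic families, over local fields of characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Our aim is to put the local Langlands correspondence for $\GL_n(E)$ into integral $p$-adic families when $E$ is a local field of characteristic $p$. Such families were conjectured by Emerton and Helm \cite{EH}, and constructed by Helm and Moss \cite{HM}, when $p$ is different from the residue characteristic. In the present case there is no $\Z_p$-valued Haar measure, and the existence of invariant lattices becomes the main problem. We determine exactly which families of smooth representations have such lattices. We also realize the integral representations of finite length, functorially, as the smooth vectors of admissible unitary Banach representations.

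\subsection{The local Langlands correspondence in $p$-adic families}
Let $E=\F_q((\varpi))$, with $q$ a power of $p$, and let $G=\GL_n(E)$. Fix a geometric Frobenius element $\Phi\in W_E$. For an $n$-dimensional Weil--Deligne representation $\rho$ over a field containing $\Q_p$, let $\LLcheck(\rho)$ be the contragredient of the representation attached to its Frobenius semisimplification by the generic correspondence of Breuil and Schneider, normalized as in \cite[\S4.2]{EH}. A smooth $A[G]$-module is \emph{admissible} if its invariants under each compact open subgroup are finitely generated over $A$.

\begin{theorem}\label{thm:families}
Let $A$ be a reduced, $p$-torsion free, complete Noetherian local ring whose residue field is finite of characteristic $p$. Let $\rho$ be a Weil--Deligne representation of $W_E$ on $A[1/p]^n$, and put
$$z_j(\rho)=q^{-j(j-1)/2}\tr{\textstyle\bigwedge^j}\rho(\Phi^{-1})\qquad(1\le j\le n).$$
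The following are equivalent.
\begin{enumerate}
\item There is an admissible, $A$-torsion free, smooth $A[G]$-module $V$ with $\kappa(\mathfrak a)\otimes_AV\cong\LLcheck(\kappa(\mathfrak a)\otimes\rho)$ for every minimal prime $\mathfrak a$ of $A$.
\item The elements $z_1(\rho),\dots,z_n(\rho),z_n(\rho)^{-1}$ are integral over $A$.
\end{enumerate}
When they hold, one may take for $V[1/p]$ any finitely generated $A[1/p][G]$-submodule of $\prod_{\mathfrak a}\LLcheck(\kappa(\mathfrak a)\otimes\rho)$ which spans each factor, and arrange that:
\begin{enumerate}\setcounter{enumi}{2}
\item $V/p^mV$ is admissible for all $m$.
\item For every finite extension $C/\Q_p$ and homomorphism $A\to\O_C$, the image of $\O_C\otimes_AV$ in $C\otimes_AV$ is the unit ball of a $G$-invariant norm.
\end{enumerate}
\end{theorem}

Condition (2) says that at every point the Newton polygon of $\rho(\Phi^{-1})$ lies above the polygon with slopes $0,1,\dots,n-1$ and has the same endpoints. Part (4) says that no part of any characteristic zero fibre is lost on completing $p$-adically.

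\begin{remark}
In \cite{EH} the family is pinned down by a genericity condition at the closed point. That condition makes no sense here, because $E$ has no non-trivial characters with values in a field of characteristic $p$. It does make sense over $A[1/p]$, where it singles out the family studied by Disegni \cite{Di}. Theorem~\ref{thm:families} applies in particular to that family.
\end{remark}

\subsection{Integral structures and Banach completions}
Let $\rec$ be the unitary local Langlands correspondence \cite{LRS}, with uniformizers corresponding to geometric Frobenius elements. Let $z_j$ be the element of the Bernstein centre acting on an irreducible complex representation $\pi$ by
$$z_j(\pi)=q^{j(n-j)/2}\tr{\textstyle\bigwedge^j}\rec(\pi)(\Phi).$$
It is defined over $\Q$ (see \S\ref{ss:centre}), so the ring $\CZ=\Z[z_1,\dots,z_{n-1},z_n^{\pm1}]$ acts on every smooth $\Q[G]$-module. Write $\CH(K)=\Z[K\backslash G/K]$ for the Hecke ring of a compact open subgroup $K$.

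\begin{theorem}\label{thm:criterion}
Let $A$ be any commutative Noetherian ring and $V$ any smooth $(A\otimes\Q)[G]$-module. The following are equivalent.
\begin{enumerate}
\item Every finitely generated $A[G]$-submodule of $V$ is admissible.
\item For all $K$ and $v\in V^K$, the $A$-module $(A\otimes\CH(K))v$ is finitely generated.
\item For all $v\in V$, the $A$-module $(A\otimes\CZ)v$ is finitely generated.
\end{enumerate}
If they hold and $V$ is finitely generated, then $V=V^\circ\otimes\Q$ for an admissible $A[G]$-submodule $V^\circ$ such that:
\begin{enumerate}\setcounter{enumi}{3}
\item $V^\circ/mV^\circ$ is admissible for every integer $m\geq1$.
\item For every Noetherian $A$-algebra $B$, the image of $B\otimes_AV^\circ$ in $B\otimes_AV$ is admissible over $B$.
\end{enumerate}
\end{theorem}

In particular integrality is a condition on the Bernstein centre alone, and it is preserved by quotients and extensions. We call a unitary Banach representation \emph{admissible} if its unit ball is admissible modulo $p$.

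\begin{theorem}\label{thm:banach}
Fix a supercuspidal support for $G$ over $\Qbar_p$ at which $\CZ$ takes integral values, and let $C/\Q_p$ be finite and sufficiently large. There is a functor $V\mapsto\Pi(V)$ from smooth $C$-representations of finite length with this support to admissible unitary Banach representations of $G$, such that $V$ is dense in $\Pi(V)$ and is exactly its space of smooth vectors. In particular $\Pi$ is fully faithful.
\end{theorem}

\begin{remark}
Condition (2) of Theorem~\ref{thm:criterion} is the \emph{local integrality} of Vign\'eras \cite{Vi} and Dat \cite{Da}, who characterized it by Emerton's inequalities on exponents \cite{Em}. The implication (2)$\Rightarrow$(3) is a variant of arguments in \cite{Da,Hu}. The difficulty lies in producing lattices. For $p$-adic fields this is the subject of the Breuil--Schneider conjecture \cite{BS}, where global methods have been used by Sorensen \cite{So} and in \cite{CEG}. For local results on tamely ramified representations in rank one see \cite{Vi,KdS,NS}. Theorem~\ref{thm:banach} is modelled on the results of Berger--Breuil \cite{BB} and Colmez \cite{Co} for $\GL_2(\Q_p)$.
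\end{remark}

\begin{remark}
We prove nothing for $p$-adic fields $E$. Moreover $V^\circ$ and $\Pi(V)$ are constructed using global choices, and we do not show that they are independent of them.
\end{remark}

\subsection{Automorphic functions as a generator}
Let $F=\F_q(t)$, with ad\`ele ring $\A$. Setting $\varpi=(t+t^{-1})^{-1}$ identifies both completions $F_\infty$ and $F_0$ with $E$. We let $G$ act at $\infty$. The results above come from a refinement of the following theorem.

\begin{theorem}\label{thm:generator}
Every smooth $\Q[G]$-module is a quotient of a direct sum of copies of $C_c^\infty(\GL_n(F)\backslash\GL_n(\A),\Q)$.
\end{theorem}

Dually, whole families of local representations can be realized in automorphic forms, where they inherit an integral structure. To prove this we construct, for an arbitrary representation induced from a supercuspidal, an Eisenstein series which is holomorphic and injective at the given point. At $0$ we use a vector of the kind appearing in Casselman's basis, and it reduces the constant term to a single summand. This gives injectivity. The poles of the local intertwining operators cancel against poles of global $L$-functions. The remaining poles come from zeros of $L$-functions, which we move by twisting.

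\subsection{The organization of the paper}
Section~\ref{sec:local} proves that the condition on the centre is necessary. Section~\ref{sec:L} contains the non-vanishing result, and Section~\ref{sec:eis} constructs the Eisenstein series and proves Theorem~\ref{thm:generator}. The other three theorems are proved in Section~\ref{sec:families}.

\section{Representation theory --- the Bernstein centre}\label{sec:local}

\subsection{Preliminaries}\label{ss:centre}
Write $\nu=|\det|$, and $\times$ or $\Ind$ for normalized induction. Let $K_m=1+\varpi^mM_n(\O_E)$, for $m\ge1$. We use the following results of Bernstein on complex representations \cite[Ch.~VI]{Re}. The centre of the category of smooth representations is the ring of regular functions on the variety of supercuspidal supports. The representations generated by their $K_m$-invariants form a direct factor of this category, equivalent to the category of $\C\otimes\CH(K_m)$-modules. The parabolic induction of the universal unramified twist of a supercuspidal representation is finitely generated and projective.

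The function $z_j$ is regular. It commutes with $\mathrm{Aut}(\C)$, because $\pi\mapsto\rec(\pi)|\cdot|^{(1-n)/2}$ does \cite[\S7]{He}. So it is defined over $\Q$. We have $z_j(\pi^\vee)=z_{n-j}(\pi)/z_n(\pi)$, with $z_0=1$, so $\CZ$ is stable under the involution induced by $g\mapsto g^{-1}$.

Given non-zero elements $\alpha_1,\dots,\alpha_n$ of a field of characteristic zero containing $q^{1/2}$, and $J\subset\{1,\dots,n\}$ with $j$ elements, put $\beta_J=q^{j(n-j)/2}\prod_{i\in J}\alpha_i$.

\begin{lemma}\label{lem:newton}
Each $\beta_J$ is integral over the ring generated by the sums $\sum_{|I|=i}\beta_I$, for $1\le i\le n$.
\end{lemma}
\begin{proof}
Let $\val$ be a valuation which is non-negative on this ring. The points defining the Newton polygon of $\prod(1+\alpha_iX)$ lie on or above the graph of $x\mapsto-\val(q)x(n-x)/2$. This function is convex, so the whole polygon does too. Thus $\val(\beta_J)\ge0$.
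\end{proof}

\subsection{Local integrality}

\begin{prop}\label{prop:necessary}
In Theorem~\ref{thm:criterion}, {\rm(2)} implies {\rm(3)}.
\end{prop}
\begin{proof}
We may assume that $V$ is generated by one vector, fixed by some $K_m$. Let $B$ be the image of $A\otimes\Q\otimes\CZ$ in $\End(V)$. We must show that $z_1,\dots,z_n,z_n^{-1}\in B$ are integral over $A$. It suffices to show that they have non-negative valuation, for every map from $B$ to an algebraically closed field $\Omega$ with a valuation $\val$ that is non-negative on $A$. Put $e=\val(q)\ge0$.

By (2), $V^{K_m}$ is a finitely generated faithful $B$-module. So $\Omega\otimes_BV$ has an irreducible admissible quotient $\pi$. Again by (2), all eigenvalues of $\CH(K)$ on $\pi^K$ have $\val\geq0$, for every $K$. The complex theory applies to $\pi$, since $\pi$ is defined over a countable field.

By \cite[Thm.~6.1]{Ze}, $\pi$ embeds in $\langle\Delta_1\rangle\times\dots\times\langle\Delta_k\rangle$ for certain segments $\Delta_a$, taken in any order in which no segment precedes a later one. Let $\langle\Delta_a\rangle$ be a representation of $\GL_{n_a}(E)$ with central character $\omega_a$, and put $\mu_a=\val(\omega_a(\varpi))/n_a$. If $\Delta_a$ precedes $\Delta_b$ then $\mu_b\le\mu_a$. We may therefore assume that $\mu_1\le\dots\le\mu_k$.

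Choose $K=K_{m'}$ so small that evaluation at $1$ is non-zero on $\pi^K$. Let $j=n_1+\dots+n_b$ and $g=\mathrm{diag}(\varpi1_j,1_{n-j})$. Then $KgK$ is the disjoint union of $q^{j(n-j)}$ cosets $ugK$, with $u$ in the unipotent radical. So for $f\in\pi^K$,
$$([KgK]f)(1)=q^{j(n-j)/2}\,\omega_1(\varpi)\cdots\omega_b(\varpi)\,f(1).$$
Let $P$ be the convex polygon starting at the origin with slopes $\mu_a$, of multiplicities $n_a$. We have shown that
\begin{equation}\label{eq:polygon}
P(j)+ej(n-j)/2\ge0
\end{equation}
for $j=n_1+\dots+n_b$. Between two such values the left side is concave, so \eqref{eq:polygon} holds for all $j\in[0,n]$.

Let the $\alpha_i$ be the eigenvalues of $\rec(\pi)(\Phi)$. Frobenius has a scalar power in any irreducible representation of $W_E$. So the valuations $v_1\le\dots\le v_{n_a}$ of the eigenvalues belonging to $\Delta_a$ have mean $\mu_a$ and consecutive differences at most $e$. Hence
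$$v_1+\dots+v_j-j\mu_a=\frac1{n_a}\sum_{i\le j<i'}(v_i-v_{i'})\ge-\frac e2\,j(n_a-j).$$
If $J$ contains $j_a$ of these eigenvalues, it follows that
$$\val(\beta_J)\ge\sum_aj_a\mu_a+\frac e2\sum_{a\ne b}j_a(n_b-j_b).$$
The right side is affine in each $j_a$ separately, so its minimum is attained with every $j_a\in\{0,n_a\}$. There it is at least the left side of \eqref{eq:polygon}, for $j=\sum j_a$. Thus $\val(z_j)\ge0$ for all $j$. Finally $\val(z_n)=0$, by considering the central elements $\varpi^{\pm1}$.
\end{proof}

\section{Non-vanishing of twisted $L$-functions}\label{sec:L}

\subsection{Statement of the result}
A character of the constant field moves the zeros of an $L$-function, but it also changes the component at $\infty$. We imitate such a character, to first order, by one which is ramified at two places and split wherever we wish. The use of auxiliary primes to control twists follows Mazur and Rubin \cite{MR}. For other non-vanishing theorems over function fields see \cite{Ul}.

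\begin{prop}\label{prop:nonvanishing}
Let $\rho$ be a complex representation of $G_F$ with finite image. Let $S\ni\infty$ be a finite set of places outside which it is unramified, and let $\mathcal S\subset\C$ be finite. There is a character $\chi$ of $G_F$ of finite order, trivial on the decomposition groups at $S$, such that for every $\rho'\subset\rho$ the function $L(s,\rho'\otimes\chi)$ is entire and has no zero in $\mathcal S$.
\end{prop}

\subsection{The proof of Proposition~\ref{prop:nonvanishing}}
Our $\chi$ will be ramified outside $S$, which makes all these functions entire. We may therefore assume that $\rho$ is the regular representation of a finite quotient $\Delta$ of $G_F$. By Weil's theorem we need only consider the $s\in\mathcal S$ for which $\alpha=q^s$ is algebraic of absolute value $q^{1/2}$. Let $\mathcal R$ be the set of these $\alpha$. Let $\deg:G_F\to\widehat\Z$ send geometric Frobenius of $\F_q$ to $1$, and write $\deg(\ker\rho)=N\widehat\Z$.

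\medskip\noindent\emph{Step 1: an auxiliary prime.}
We claim that $\Q(\mathcal R)$ has infinitely many primes $\lambda\mid\ell$ of degree one for which there is $d\in N\Z$ with
$$q^d\equiv1,\qquad\alpha^d\equiv-1\pmod\lambda\quad\text{for all }\alpha\in\mathcal R.$$
Let $\Lambda$ be the group generated by $q$ and $\mathcal R$, and define $w:\Lambda\to\Z$ by $|\beta|=q^{w(\beta)/2}$. By Kummer theory the absolute Galois group of $\Q(\mathcal R,\mu_{2^\infty})$ has open image in $\Hom(\Lambda,\Z_2(1))$. So the image contains $2^hw$, times a generator of $\Z_2(1)$, for some $h$. For any $k>h$, Chebotarev's theorem now gives infinitely many $\lambda$ of degree one with $\ell\equiv1\bmod2^k$ and $\beta^{(\ell-1)/2^{h+1}}\equiv(-1)^{w(\beta)}$ for all $\beta\in\Lambda$. Take $k$ large, and let $d$ be a suitable odd multiple of $(\ell-1)/2^{h+1}$.

Fix such a $\lambda$ with $\ell$ large, and put
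$$X=\bigoplus_{\alpha\in\mathcal R}\Z_\ell[\Delta]\otimes\alpha^{-\deg},\qquad\Xbar=X/\ell X,\qquad\Xbar{}^*=\Hom(\Xbar,\mu_\ell).$$
Choose $g\in\ker\rho$ of degree $d$. It acts trivially on $\mu_\ell$, and by $-1$ on $\Xbar$ and $\Xbar{}^*$.

Call a place $x$ \emph{silent} if neither $\Xbar$ nor $\Xbar{}^*$ has non-zero invariants under $G_{F_x}$. By local duality and the Euler characteristic formula, all their local cohomology then vanishes. The places of $S$ are silent for large $\ell$, because neither $\alpha$ nor $q/\alpha$ is a root of unity.

\medskip\noindent\emph{Step 2: a pairing.}
Let $U_0=\mathbb P^1\setminus S$ and $U=U_0\setminus Q$, where $Q$ is a finite set of silent places. The groups $H^i_c(U,\Xbar)=H^i(U,\Xbar)$ are independent of $Q$, and vanish unless $i=1,2$. The same holds for $\Xbar{}^*$. For $\psi\in H^1(U,\F_\ell)$ put
$$\langle c,c^*\rangle_\psi=\tr(c\cup c^*\cup\psi),\qquad c\in H^1_c(U,\Xbar),\quad c^*\in H^1(U,\Xbar{}^*).$$
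By Artin--Verdier duality \cite[II.3]{Mi}, this pairing is perfect if and only if $\cup\psi:H^1_c(U,\Xbar)\to H^2_c(U,\Xbar)$ is bijective.

It is perfect for $\psi=\deg$. Indeed $\cup\deg$ is, up to sign, the natural map from the invariants to the coinvariants of Frobenius on $H^1_c(U_{0,\overline\F_q},\Xbar)$, so it is enough that Frobenius be semisimple. Up to twists, this space is a sum of copies of $H^1_c$ of the $\Delta$-cover of $U_0$. There Frobenius is killed by the product of a polynomial $Y^e-1$ and the minimal polynomial of the Frobenius endomorphism of the Jacobian. By Weil's theorems this product is separable. It does not depend on $\ell$, so it remains separable modulo large $\ell$.

Let $c$ and $c^*$ now run through cocycles of $\pi_1(U_0)$ representing bases. Since $\Pic U_0=0$, the group $H^2(U_0,\mu_\ell)$ injects into $\bigoplus_{x\in S}\mathrm{Br}(F_x)$. As $c$ is locally trivial, $c\cup c^*=db$ for a cochain $b$. At a silent place $x$ we have $c=dm_x$ for a unique $m_x\in\Xbar$. Then $b_x=b-m_x\cup c^*$ is a cocycle of $G_{F_x}$, which we view in $F_x^\times/F_x^{\times\ell}$. In the cone complex computing $H^*_c$, the class $c\cup c^*$ is represented by $(db,(m_x\cup c^*)_x)$, and hence by $(0,(-b_x)_x)$. Viewing $\psi$ as an id\`ele class character, we obtain, with a universal sign,
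\begin{equation}\label{eq:pairing}
\langle c,c^*\rangle_\psi=\pm\sum_{x\in S\cup Q}\psi(b_x).
\end{equation}

\medskip\noindent\emph{Step 3: two places.}
Fix a generator $\zeta$ of $\mu_\ell$. For $x\in S$ choose $\gamma_x\in\ker\rho$ in the inertia group at $x$, with $\gamma_x(u^{1/\ell})=\zeta^{v_x(u)}u^{1/\ell}$ for $u\in F_x^\times$. This is possible as $\ell\nmid|\Delta|$. The $\gamma_x$ act trivially on $\Xbar$ and $\mu_\ell$, and all $c$ and $c^*$ vanish on them. So $b$ is a homomorphism on the group they generate, and $\gamma=\prod_{x\in S}\gamma_x^{\deg x}$ satisfies
$$\log_\zeta b(\gamma)=\sum_{x\in S}\deg(x)\,v_x(b_x).$$
By the product formula, $\gamma$ fixes the $\ell$-th roots of all $S$-units.

Choose distinct places $y,y'\notin S$ with arithmetic Frobenius elements $g$ and $g\gamma$, in a finite quotient of $\pi_1(U_0)$ through which all our modules, cochains and Kummer extensions factor. They are silent; take $Q=\{y,y'\}$. The classes $b_y$ and $b_{y'}$ are unramified, and so are represented by units. We have $m_y=m_{y'}$, $c^*(g\gamma)=c^*(g)$ and $b(g\gamma)=b(g)b(\gamma)$. In terms of $\ell$-th power residue symbols this says that $(b_{y'}/y')=(b_y/y)\,b(\gamma)$. Also $(u/y')=(u/y)$ for every $S$-unit $u$.

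Since $\Pic U_0=0$, there is thus an id\`ele class character $\psi$ which is trivial on $F_x^\times$ for $x\in S$, unramified outside $Q$, and given on $\O_y^\times\times\O_{y'}^\times$ by
$$\psi(u,u')=\log_\zeta(u'/y')-\log_\zeta(u/y).$$
By \eqref{eq:pairing} we have $\langle\ ,\ \rangle_\psi=\pm\langle\ ,\ \rangle_{\deg}$. So $\cup\psi$ is bijective.

\medskip\noindent\emph{Step 4: conclusion.}
Let $\chi=\zeta_\ell^\psi$, with values in $\Z_\ell[\zeta_\ell]$. Modulo $(\zeta_\ell-1)^2$ we have $\chi=1+(\zeta_\ell-1)\psi$ and $\ell=0$. A minimal model of the perfect complex $R\Gamma_c(U,X\otimes\chi)$ lies in degrees $1$ and $2$. Its differential is $(\zeta_\ell-1)D$, where $D$ reduces to $\pm\cup\psi$. So $D$ is invertible, and the complex is acyclic after inverting $\ell$. By the trace formula the $L$-function of $\rho\otimes\chi$ on $U$ does not vanish when $q^s\in\mathcal R$. The missing Euler factors are finite and non-zero on the line $\mathrm{Re}\,s=1/2$. \qed

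\section{Eisenstein series in families}\label{sec:eis}

\subsection{The set-up}\label{ss:setup}
Let $M=\GL_{n_1}\times\dots\times\GL_{n_k}$ be a Levi subgroup of $\GL_n$. Let $P$ be the upper triangular parabolic subgroup with Levi factor $M$, and $\bar P$ its opposite. The letter $Q$ now denotes any parabolic subgroup with Levi factor $M$, and $N_Q$ its unipotent radical. It corresponds to an ordering of $\{1,\dots,k\}$, and $\inv(Q)$ is the set of pairs $i<j$ which this ordering inverts.

Let $\sigma=\sigma_1\otimes\dots\otimes\sigma_k$ be an irreducible complex supercuspidal representation of $M(E)$. Write $i\sim j$ if $\sigma_j\cong\sigma_i\nu^m$ for some $m\in\Z$. Write $\sigma_i=\tau_i\nu^{a_i}$, where $\tau_i$ has central character of finite order, in such a way that $\tau_i=\tau_j$ and $a_i-a_j\in\Z$ whenever $i\sim j$.

\begin{lemma}\label{lem:globalize}
There are cuspidal representations $\Sigma_i$ of $\GL_{n_i}(\A)$, attached to Galois representations with finite image, such that, with $L_{ij}(s)=L(s,\Sigma_i\times\Sigma_j^\vee)$:
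\begin{enumerate}
\item $\Sigma_{i,\infty}\cong\Sigma_{i,0}\cong\tau_i$.
\item If $i\sim j$ then $\Sigma_i=\Sigma_j$.
\item If $i\not\sim j$ then $L_{ij}$ is entire and $L_{ij}(1+a_i-a_j)\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The representation $\rec(\tau_i)$ has finite image. By the theorem of Katz and Gabber \cite[\S1.4]{Ka} it extends to a representation of the Galois group of $\F_q(\varpi)$ with the same image. Let $\rho_i$ be the restriction to $G_F$. It is irreducible, and restricts to $\rec(\tau_i)$ at $0$ and $\infty$. Treat the classes for $\sim$ one at a time. Twist the representation $\rho_i$ of the current class by the character obtained from Proposition~\ref{prop:nonvanishing}, applied to $\bigoplus_j\rho_i\otimes\rho_j^\vee$, with $j$ in the earlier classes. Here $S\supset\{0,\infty\}$, and $\mathcal S$ consists of all numbers $a_i-a_j$ and $1+a_i-a_j$. With the functional equation, this gives (3). Lafforgue's theorem \cite[VI.9, VII.5]{La} provides cuspidal representations matching the $\rho_i$ at every place.
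\end{proof}

For $s\in\C^k$ let $I_Q(s)=\bigotimes'_xI_{Q,x}(s)$ be the representation induced from $\bigotimes_i\Sigma_i\nu^{s_i}$. As usual its space is identified with a fixed one, by restriction to the standard maximal compact subgroup. Put $R=\C[q^{\pm s_1},\dots,q^{\pm s_k}]$, and let $\CI_P$ be the $R[G]$-module of polynomial sections of $I_{P,\infty}(s)$. Its fibre at $a=(a_i)$ is $\Ind_P^G\sigma$. Let $S$ consist of $0$, $\infty$ and the places where some $\Sigma_i$ ramifies.

\subsection{Intertwining operators}
Let $J_{Q'|Q}$ and $J_{Q'|Q,x}$ be the standard global and local intertwining operators. They factor into operators of rank one, about which we recall the following facts \cite[\S I]{MW1}. Let $\tau,\tau'$ be supercuspidal, let $L(u)=L(u,\tau\times\tau'^\vee)$ and $L'(u)=L(u,\tau'\times\tau^\vee)$, and consider $J(u):\tau\nu^u\times\tau'\to\tau'\times\tau\nu^u$.
\begin{enumerate}
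\item[(a)] $L(u)$ has no zeros. Its poles are simple, and occur exactly where $\tau\nu^u\cong\tau'$. The operator $J(u)/L(u)$ is entire.
\item[(b)] The composite of $J(u)$ with the operator in the opposite direction is a constant multiple of $L(u)L'(-u)/L(1+u)L'(1-u)$.
\item[(c)] If $\tau\nu^{u+1}\cong\tau'$, the image of $J(u)$ is a generalized Steinberg representation.
\end{enumerate}
Write $s_{ij}=s_i-s_j$, and put
$$N_{Q,x}=\prod_{\inv(Q)}\frac{L_{ij,x}(1+s_{ij})}{L_{ij,x}(s_{ij})}\cdot J_{Q|P,x}.$$
For $x\notin S$ this operator preserves the normalized spherical vector $f_x$.

Let $x\in S\setminus\{0,\infty\}$. By Schneider and Zink \cite[\S6]{SZ} (compare \cite[Thm.~3.7]{CEG}) there is an irreducible representation $\kappa_x$ of $\GL_n(\O_x)$ with the following property. An irreducible tempered representation in the Bernstein block of $I_{P,x}(s)$ contains $\kappa_x$ once if its parameter has zero monodromy, and not at all otherwise. Let $e_x$ be a primitive idempotent belonging to $\kappa_x$. The parameter of $I_{P,x}(0)$ has finite image, so $e_xI_{P,x}(s)$ is a line. Let $f_x$ be a generator, independent of $s$.

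\begin{lemma}\label{lem:type}
For $x\ne0,\infty$ and every $Q$, the section $N_{Q,x}f_x$ is entire.
\end{lemma}
\begin{proof}
Each $\Sigma_{i,x}$ is induced from unitary supercuspidal representations. So $N_{Q,x}$ is a product of operators induced from operators $L(1+u)L(u)^{-1}J(u)$. Each factor commutes with $\GL_n(\O_x)$. By (a) and (c) its poles are simple, and each residue takes values in a representation induced from a generalized Steinberg representation and some supercuspidals. As a representation of $\GL_n(\O_x)$, this agrees with an irreducible tempered representation with non-zero monodromy. So every residue kills the $\kappa_x$-isotypic part.
\end{proof}

\subsection{Injective Eisenstein series}
For a compact open subgroup $U$ of $\prod_{x\neq\infty}\GL_n(\O_x)$, put $\CY_U=\GL_n(F)\backslash\GL_n(\A)/U$. We write $C^\infty(\CY_U,-)$ for the functions fixed by an open subgroup of $G$. If $U$ contains $\GL_n(\O_x)$, then the spherical Hecke ring $\T_x=\Z[T_{x,1},\dots,T_{x,n-1},T_{x,n}^{\pm1}]$ acts on them.

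\begin{prop}\label{prop:eis}
For some $U$ containing $\GL_n(\O_x)$ for all $x\notin S$, there is an $R[G]$-linear map $\CE_P:\CI_P\to C^\infty(\CY_U,R)$ such that:
\begin{enumerate}
\item Its specialization $\Ind_P^G\sigma\to C^\infty(\CY_U,\C)$ at $a$ is injective.
\item For $x\notin S$, the ring $\CZ\otimes\T_x$ acts on its image through a subring of $R$ which is finite over $\CZ$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\phi\in I_{\bar P,0}(s)$ be supported on $\bar P(F_0)N_P(\O_0)$, and equal on $N_P(\O_0)$ to a fixed non-zero vector. Put $f_0=J_{P|\bar P,0}\phi$. For $f\in\CI_P$ put
$$\Psi=f\otimes f_0\otimes\bigotimes_{x\ne0,\infty}f_x.$$
The Eisenstein series $\Eis(\Psi,s)$ is rational in the $q^{-s_i}$, with a denominator independent of the group variable. It is holomorphic wherever all the $J_{Q|P}\Psi$ are \cite[I.4.10, IV.1]{MW2}. We first show that it is holomorphic at $a$.

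\medskip\noindent\emph{Step 1: the possible poles.}
We have $J_{P|\bar P,0}=J_{P|Q,0}J_{Q|\bar P,0}$. By (b), therefore, up to a constant,
\begin{equation}\label{eq:at0}
N_{Q,0}f_0=\prod_{\inv(Q)}\frac{L_{ji,0}(-s_{ij})}{L_{ji,0}(1-s_{ij})}\cdot J_{Q|\bar P,0}\phi.
\end{equation}
Apply (a) to $J_{Q|\bar P,0}$ and to $J_{Q|P,\infty}$, and Lemma~\ref{lem:type} at the other places. We find that $J_{Q|P}\Psi$ is an entire section multiplied by
$$\prod_{i<j}L_{ji,0}(-s_{ij})\prod_{\inv(Q)}b_{ij}(s_{ij}),\qquad\text{where }\ 
b_{ij}(u)=\frac{L_{ij}(u)\,L_{ij,\infty}(1+u)}{L_{ij}(1+u)\,L_{ji,0}(1-u)}.$$
Each $b_{ij}$ is regular at $a_i-a_j$. For $i\not\sim j$ this follows from (a) and Lemma~\ref{lem:globalize}(3). For $i\sim j$, the number $a_i-a_j$ is an integer. On the integers, the Artin $L$-function $L_{ij}$ has no zeros and has just two simple poles, at $0$ and $1$. The local factors have just a simple pole at $0$. So at $u=1$ the pole of $L_{ij}(u)$ cancels with that of $L_{ji,0}(1-u)$. At $u=0$ the two global poles cancel. At $u=-1$ the pole of $L_{ij,\infty}(1+u)$ cancels with that of $L_{ij}(1+u)$.

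Near $a$, then, $\Eis(\Psi,s)$ has at worst simple poles along the hyperplanes $H=\{s_i=s_j\}$ with $\sigma_i\cong\sigma_j$.

\medskip\noindent\emph{Step 2: there is no pole along $H$.}
At a general point of $H$ the section $\Psi$ has at most a simple pole. So it suffices to show that the Eisenstein series of every regular section vanishes there. The operators of rank one attached to the pairs other than $\{i,j\}$ are regular at such a point. By the functional equation we may thus assume that $j=i+1$. We then need to know that the self-intertwining operator $\mathcal M(u)$ for $\Sigma_i\nu^{u/2}\times\Sigma_i\nu^{-u/2}$ equals $-1$ at $u=0$, for the functional equation then reads $\Eis=-\Eis$ on $H$.

We recall the argument of Keys and Shahidi \cite[\S6]{KS}. The operator is regular on the unitary axis, and $\mathcal M(0)$ is scalar by irreducibility. The Whittaker coefficient of the Eisenstein series is $L^{S'}(1+u,\Sigma_i\times\Sigma_i^\vee)^{-1}$ times a finite product of Jacquet integrals, for a large finite set $S'$. These integrals are entire and are non-zero functionals for every $u$. So the coefficient is $uW+O(u^2)$ with $W\ne0$. The functional equation gives $W=-W\circ\mathcal M(0)$, as required.

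\medskip\noindent\emph{Step 3: definition of $\CE_P$.}
The ring $R$ is factorial and $\CI_P$ is finitely generated. So there is $D\in R$ with $D(a)=1$ such that $\CE_P(f)=D\cdot\Eis(\Psi,s)$ takes values in $R$ for every $f$.

\medskip\noindent\emph{Step 4: injectivity.}
The constant term of $\Eis(\Psi,s)$ along $P$ is
$$h\mapsto\sum_w(J_{w^{-1}Pw|P}\Psi)(w^{-1}h),$$
where $w$ runs over permutation matrices representing $\mathrm{Norm}(M)/M$ \cite[II.1.7]{MW2}. Let $w\neq1$ and $Q=w^{-1}Pw$. The integral defining $(J_{Q|\bar P,0}\phi)(w^{-1})$ involves only values of $\phi$ on $N_Qw^{-1}=w^{-1}N_P$. This set does not meet the open cell $\bar PP$. By \eqref{eq:at0}, the term indexed by $w$ therefore vanishes whenever $h_0\in M(F_0)$.

For such $h$ the constant term is just $\Psi(h)$. Now $f_0(1)$ is a non-zero vector independent of $s$, and the $f_x$ are non-zero. So the constant term is non-zero at $s=a$ whenever $f$ is. This proves (1).

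\medskip\noindent\emph{Step 5: Hecke eigenvalues.}
The element $z_j$ acts by $\sum_{|J|=j}\beta_J$, where the $\alpha$'s are the $q^{-s_i}$, each repeated $n_i$ times and multiplied by roots of unity. The Galois representations have finite image, so $T_{x,j}$ acts by $\sum_{|J|=j}\zeta_J\beta_J^{\deg x}$ for some roots of unity $\zeta_J$. So (2) follows from Lemma~\ref{lem:newton}.
\end{proof}

\begin{df}
A $G$-equivariant map $r$ with source $C_c^\infty(\CY_U,\Q)$ is \emph{Hecke finite} if there are a place $x$ with $\GL_n(\O_x)\subset U$ and an ideal $\mathfrak I\subset\CZ\otimes\T_x$, with quotient finite over $\CZ$, such that $r$ kills $\mathfrak I\,C_c^\infty(\CY_U,\Q)$.
\end{df}

The next result contains Theorem~\ref{thm:generator}, since the modules $C_c^\infty(K\backslash G,\Q)$ generate the category of smooth $\Q[G]$-modules.

\begin{cor}\label{cor:generator}
For each compact open subgroup $K$, the module $\mathcal P=C_c^\infty(K\backslash G,\Q)$ is the sum of the images of finitely many Hecke finite maps.
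\end{cor}
\begin{proof}
Let $\mathcal P'$ be the sum of all such images. As $\mathcal P$ is cyclic, it suffices to prove that $\mathcal P'=\mathcal P$. Otherwise $\C\otimes\mathcal P/\mathcal P'$ has an irreducible quotient $\pi$. Embed $\pi^\vee$ in some $\Ind_P^G\sigma$. The transpose of $\CE_P$ is a Hecke finite map from $C_c^\infty(\CY_U,\Q)$ to the smooth $R$-dual $\CI_P^\vee$. By Proposition~\ref{prop:eis}(1) its composite with $\CI_P^\vee\to\Ind_P^G\sigma^\vee\to\pi$ is non-zero. Since $\CI_P^\vee$ is projective, its map to $\pi$ lifts to $\C\otimes\mathcal P$. We obtain a Hecke finite map to $\C\otimes\mathcal P$ with non-zero image in $\pi$. But its components along a $\Q$-basis of $\C$ are Hecke finite too, so its image lies in $\C\otimes\mathcal P'$. This is a contradiction.
\end{proof}

\section{The local Langlands correspondence in families}\label{sec:families}

\subsection{Reduction theory}
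The point of the following lemma is that $q$ need not be inverted.

\begin{lemma}\label{lem:finite}
If $\GL_n(\O_x)\subset U$ and $K\subset\GL_n(\O_E)$ is open, then $\Z[\CY_U/K]$ is a finitely generated $\T_x$-module.
\end{lemma}
\begin{proof}
A point of $\CY_U/K$ is a bundle $\mathcal V=\bigoplus\O(d_i)$ on $\mathbb P^1$, with $d_1\ge\dots\ge d_n$, together with one of finitely many level structures away from $x$. Up to a choice of conventions, $T_{x,j}[\mathcal V]$ is the sum of the subsheaves of $\mathcal V$ with quotient $\kappa(x)^j$.

Suppose that $d_j-d_{j+1}\ge2\deg x$. Write $\mathcal V=\CF\oplus\CG$, where $\CF$ is the sum of the first $j$ summands. Then $T_{x,n-j}[\CF\oplus\CG(x)]$ has $\mathcal V$ as one of its terms. Every other term is an extension of a sheaf $\CG'$ by a sheaf $\CF'$, where $\CF(-x)\subset\CF'\subsetneq\CF$ and $\CG\subsetneq\CG'\subset\CG(x)$. By the assumption on the gap this extension splits, and the degrees in $\CF'$ are at least those in $\CG'$. So its degree sequence is strictly smaller than $(d_i)$ in the dominance order.

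Only finitely many sequences lie below a given one. By induction, the module is generated by the points all of whose gaps are less than $2\deg x$. Up to powers of $T_{x,n}$, there are finitely many of them.
\end{proof}

\begin{cor}\label{cor:finite}
Let $B$ be a commutative ring, and let $\mathfrak I\subset B\otimes\T_x$ be an ideal with quotient finite over $B$. There is a finitely generated $B$-module $Y_K$ such that $C^\infty(\CY_U,\Lambda)[\mathfrak I]^K=\Hom_B(Y_K,\Lambda)$ for every $B$-module $\Lambda$. In particular each function killed by $\mathfrak I$ takes values in a finitely generated submodule of $\Lambda$.
\end{cor}
\begin{proof}
Take $Y_K=B[\CY_U/K]/\mathfrak I\,B[\CY_U/K]$.
\end{proof}

\subsection{The proofs of Theorems~\ref{thm:criterion} and~\ref{thm:families}}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Clearly (1) implies (2), and (2) implies (3) by Proposition~\ref{prop:necessary}. Assume (3). We may suppose that $V$ is generated by vectors $v_1,\dots,v_h$ fixed by $K=K_m$. It suffices to construct an admissible $V^\circ$ which contains them and satisfies (4) and (5).

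Choose finitely many maps $r_i:C_c^\infty(\CY_{U_i},\Q)\to\mathcal P$ as in Corollary~\ref{cor:generator}. Using rational Haar measures, define $\xi_i:V\to C^\infty(\CY_{U_i},V^K)$ by
$$\int_{\CY_{U_i}}\varphi(y)\,\xi_i(v)(y)\,dy=\int_Gr_i(\varphi)(g)\,gv\,dg\qquad(\varphi\in C_c^\infty(\CY_{U_i},\Q)).$$
These maps are $A[G]$-linear and natural in $V$. They are therefore $\CZ$-linear for the action of $\CZ$ on $V^K$. The involution $g\mapsto g^{-1}$ preserves $\CZ$ and $\T_x$. Since $r_i$ is Hecke finite, the image of $\xi_i$ is thus killed by an ideal $\mathfrak I_i\subset\CZ\otimes\T_{x_i}$ with quotient finite over $\CZ$.

The images of the $r_i$ span $\mathcal P$, so the common kernel of the $\xi_i$ has no non-zero $K$-invariants. It is a subrepresentation of a representation generated by its $K$-invariants, and so it is zero.

Let $\Lambda\subset V^K$ be the $A\otimes\CZ$-submodule generated by the values of all the $\xi_i(v_j)$. By Corollary~\ref{cor:finite} and (3), it is finitely generated over $A$. Put
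$$V^\circ=\{v\in V:\ \text{every $\xi_i(v)$ takes values in $\Lambda$}\}.$$
This is an $A[G]$-submodule containing the $v_j$. As $V$ is a $\Q$-vector space, for every integer $m'\ge0$ the map
$$V^\circ/m'V^\circ\longrightarrow\bigoplus_iC^\infty(\CY_{U_i},\Lambda/m'\Lambda)[\mathfrak I_i]$$
is injective. The target is admissible, by Corollary~\ref{cor:finite}. So $V^\circ$ is admissible and (4) holds.

For (5), note that the maps $\xi_i$ for $B\otimes_AV$ again have no common kernel. On the image of $B\otimes_AV^\circ$ they give functions with values in the image of $B\otimes_A\Lambda$, which is finitely generated over $B$. Now apply Corollary~\ref{cor:finite} once more.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:families}]
Over an algebraic closure, $\LLcheck(\kappa(\mathfrak a)\otimes\rho)$ is a subquotient of a representation induced from a supercuspidal. The corresponding representation of $W_E$ is the semisimplification of $\rho^\vee|\cdot|^{(n-1)/2}$. So $z_j$ acts on $\prod_{\mathfrak a}\LLcheck(\kappa(\mathfrak a)\otimes\rho)$ by the scalar $z_j(\rho)$.

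If $V$ exists, then $V[1/p]$ embeds in this product and satisfies condition (2) of Theorem~\ref{thm:criterion}. So it satisfies condition (3). Applying this to a vector with non-zero image in each factor, we obtain the required integrality. Conversely, this integrality gives condition (3) for every $A[1/p][G]$-submodule of the product. For a finitely generated one take $V=V^\circ$. An admissible $\O_C$-lattice contains no line, and so is the unit ball of a norm.
\end{proof}

\subsection{Smooth vectors}
We prove Theorem~\ref{thm:banach} by showing that any $V$ can be cut out of a space of automorphic forms by Hecke operators away from $\infty$. Such equations persist under $p$-adic completion.

Identify $\Qbar_p$ with $\C$, and let $\sigma$ represent the given support. We keep the notation of Section~\ref{sec:eis}. The conclusions of Lemma~\ref{lem:globalize} are symmetric in the indices. So the same $\Sigma_i$ give maps $\CE_Q$ for all $Q$. Choose $K=K_m$ so small that it fixes the vectors $\phi$ used for all $Q$, and that the $\CI_Q$ are generated by their $K$-invariants. Let $H_0$ and $H_\infty$ be the copies of $H=\C\otimes\CH(K)$ at $0$ and $\infty$, and let $d=\dim(\Ind_P^G\sigma)^K$.

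Let $\widehat R$ be the completion of $R$ at $a$, and $W_0$ the group of permutations $w$ with $\sigma_{w(i)}\cong\sigma_i$ for all $i$. The completion of the complex Bernstein centre at $\sigma$ is $Z=\widehat R^{W_0}$, a regular local ring of dimension $k$. Let $\widehat H$ be the corresponding completion of $H$. By \cite{BK} the block of $\sigma$ is the module category of a tensor product of affine Hecke algebras of type $A$. This algebra is finite free over its centre, generically central simple, and of global dimension $k$. Hence $\widehat H$ is a free $Z$-order in a central simple algebra of degree $d$, and its localizations at primes of height one are hereditary \cite[Prop.~2.17]{IW}.

Let $\CF$ now denote the space of functions on $\GL_n(F)\backslash\GL_n(\A)$ which are smooth at $\infty$, fixed by $K$ at $0$, fixed by $e_x$ at the other places of $S$, and spherical outside $S$. Let $\mathfrak m$ be the maximal ideal of $\T=\C\otimes\bigotimes_{x\notin S}\T_x$ attached to $I_P(a)$, and put $\CA=\bigcup_h\CF[\mathfrak m^h]$. Let $\CC$ be the span of the evaluation functionals on $\CF^K$, so that $\CF^K=\CC^*$. It is a right module over $\T\otimes H_0\otimes H_\infty$, and is finitely generated over $\C\otimes\T_x$ by Lemma~\ref{lem:finite}. Its $\mathfrak m$-adic completion $\widehat\CC$ has continuous dual $\CA^K$.

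\begin{lemma}\label{lem:rank}
The actions of the Bernstein centre on $\widehat\CC$ at $0$ and $\infty$ agree. They make it a finitely generated torsion free $Z$-module of rank at most $d^2$. Every irreducible subquotient of $\CA$ has supercuspidal support $\sigma$.
\end{lemma}
\begin{proof}
View $\CC$ as a space of compactly supported functions. It is spanned by pseudo-Eisenstein series, and is the direct sum of the subspaces attached to the classes of cuspidal data \cite[II.1.12, II.2.4]{MW2}. By the classification theorem of Jacquet and Shalika \cite[Thm.~4.4]{JS}, only one summand can have $\mathfrak m$ in its support. It is the summand $\CC_\Sigma$ which pairs with the Eisenstein series of $I_P(s)$.

Let $\mathcal V$ be the $\Frac R$-vector space spanned by those Eisenstein series which satisfy the conditions defining $\CF^K$. Its dimension is at most $d^2$. The map $\CC_\Sigma\to\mathcal V^*$ is injective. Indeed pseudo-Eisenstein series are integrals of Eisenstein series, so an element of the kernel is orthogonal to its own complex conjugate.

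Let $W$ be the finite group of automorphisms of $R$ generated by the permutations preserving each class for $\sim$, and by the unramified twists fixing the $\Sigma_i$. By the functional equations $W$ acts on $\mathcal V$, through its action on the values of functions. Evaluation functionals are invariant. So $\CC_\Sigma$ lies in $(\mathcal V^*)^W$, a vector space of dimension at most $d^2$ over $\Frac R^W$. It is an $R^W$-submodule, since the datum of a pseudo-Eisenstein series may be multiplied by an invariant function.

The ring $\T$ and both Bernstein centres act on $\mathcal V^*$ through $R^W$. The two centres act by the same homomorphism, by Lemma~\ref{lem:globalize}(1). By \cite{JS} again, the image of $a$ is the only point of $\Spec R^W$ above $\mathfrak m$. The stabilizer of $a$ in $W$ is $W_0$, so the completed local ring at this point is $Z$. This proves the first two assertions. The same argument, with smaller level at $\infty$, proves the third.
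\end{proof}

\begin{prop}\label{prop:centralizer}
The $\widehat H_\infty$-module $\widehat\CC$ is a generator, and each of its endomorphisms is given by an element of $\widehat H_0$.
\end{prop}
\begin{proof}
For each $Q$, the transpose of $\CE_Q$ gives a map $\widehat\CC\to\Hom_R(\CI_Q^K,\widehat R)$. The target is projective over $\widehat H_\infty$, and the map is surjective modulo the maximal ideal of $\widehat R$. Every simple module is a quotient of one of these reductions. As in Corollary~\ref{cor:generator}, it follows that $\widehat H_\infty$ is a quotient of a power of $\widehat\CC$.

The generic fibre of $\widehat\CC$ is thus a non-zero module over that of $\widehat H_0\otimes_Z\widehat H_\infty$, which is central simple of degree $d^2$. By Lemma~\ref{lem:rank} its dimension is exactly $d^2$. So the two algebras are generically the centralizers of one another. Hence $\Gamma=\End_{\widehat H_\infty}(\widehat\CC)$ is an order containing $\widehat H_0^{\mathrm{op}}$, in the same algebra.

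Let $\mathfrak p\subset Z$ have height one. Since $\widehat H_{\mathfrak p}$ is hereditary, $\widehat\CC_{\mathfrak p}$ is a projective generator. So $\Gamma_{\mathfrak p}$ is Morita equivalent to $\widehat H_{\mathfrak p}$, and has as many simple modules as $\widehat H^{\mathrm{op}}_{0,\mathfrak p}$. But an order properly containing a hereditary order has fewer simple modules \cite[\S\S39--40]{Rei}. Thus $\Gamma_{\mathfrak p}=\widehat H^{\mathrm{op}}_{0,\mathfrak p}$. Being free over $Z$, the ring $\widehat H_0^{\mathrm{op}}$ is the intersection of these localizations, and so equals $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:banach}]
Let $V$ have finite length and support $\sigma$. Then
$$\mathcal D(V)=\Hom_G(V,\CA)=\Hom_{\widehat H_\infty}(\widehat\CC,(V^K)^*)$$
is a finite-dimensional $H_0$-module. For a generator $\widehat\CC$ with endomorphism ring $\Gamma$, the map $\Hom(\widehat\CC,Y)\otimes_\Gamma\widehat\CC\to Y$ is bijective for every module $Y$. Take $Y=(V^K)^*$, dualize, and apply Proposition~\ref{prop:centralizer}. We find that the evaluation map
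\begin{equation}\label{eq:bidual}
V\longrightarrow\Hom_{H_0}(\mathcal D(V),\CA)
\end{equation}
is bijective on $K$-invariants. By the last assertion of Lemma~\ref{lem:rank} it is bijective.

The Hecke eigenvalues defining $\mathfrak m$ lie in the field generated by $q^{1/2}$, the $q^{-a_i}$ and finitely many roots of unity. Let $C$ contain this field and the coefficients of the $e_x$. Then $\CA$ is defined over $C$, and \eqref{eq:bidual} holds with coefficients in $C$, which we use from now on.

Let $\mathcal B_h$ be the Banach space of bounded $C$-valued functions which are uniformly continuous for right translation by $G$, satisfy the conditions defining $\CF$ away from $\infty$, and are killed by $\mathfrak m^h$. The algebra $H_0$ acts on it by bounded operators. Fix $x\notin S$. By hypothesis and Proposition~\ref{prop:eis}(2), the eigenvalues of $\T_x$ at $\mathfrak m$ lie in $\O_C$. So $\mathfrak m^h$ contains an ideal of $\O_C\otimes\T_x$ with quotient finite over $\O_C$. Corollary~\ref{cor:finite} now shows that $\mathcal B_h$ is admissible, and that every element of $\CF[\mathfrak m^h]$ is bounded. Thus $\CF[\mathfrak m^h]$ is the space of smooth vectors in $\mathcal B_h$.

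For large $h$, \eqref{eq:bidual} therefore identifies $V$ with the smooth vectors of the admissible unitary representation $\Hom_{H_0}(\mathcal D(V),\mathcal B_h)$. Let $\Pi(V)$ be the closure of $V$ in it. It is independent of $h$ and functorial in $V$, and has the stated properties. A continuous equivariant map $\Pi(V)\to\Pi(V')$ carries $V$ into $V'$, and is determined by this restriction. So $\Pi$ is fully faithful.
\end{proof}

\end{document}
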